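\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,microtype}
\usepackage[margin=0.95in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\wt}{\widetilde}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ad}{\operatorname{Ad}}
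\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\Kum}{\operatorname{Kum}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HM}{H_{\mathrm{mot}}}
\title{Motives of generic character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the rational motive of the character variety of a punctured
surface with generic semisimple monodromy and algebraic eigenvalues, in
terms of its weight-graded cohomology ring. The genus and the reductive
group are arbitrary. The motive is assembled from Kummer motives of
eigenvalue ratios by an explicit operator. It is a sum of shifted Tate
motives when the monodromies have finite order modulo the center, and in
genus at least two this condition is necessary. We deduce formulas for
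motivic cohomology and rational $K$-theory, describe the periods, and
decide when the mixed Hodge structure splits, a question raised by
Mellit. The proof shows that an element of the unipotent motivic Galois
group is determined by its effect on the class of the symplectic form.
\end{abstract}
\maketitle

\section{Introduction}

Hausel and Rodriguez-Villegas conjectured that the holomorphic symplectic
form of a character variety satisfies a hard Lefschetz theorem with respect
to the weight filtration~\cite{HRV}. Mellit proved this \emph{curious
Lefschetz} property for $\GL_n$ with generic semisimple
monodromy~\cite{Mellit}.

That property concerns the graded pieces of the weight filtration. Periods
and higher Chow groups depend also on the extensions between these pieces.
Mellit observed that the real mixed Hodge structure splits when all
eigenvalues have absolute value one, and expected this to fail in
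general~\cite[\S1.5]{Mellit}. The motives of Higgs moduli spaces have been
studied by Hoskins and Pepin Lehalleur~\cite{HPL}, but the nonabelian Hodge
correspondence is not algebraic and does not transport motives.

This paper determines all the extensions, both in Hodge theory and in
Voevodsky's category. They are controlled by the periods of the symplectic
form, which in turn are logarithms of eigenvalues.

Let $G\ne1$ be a connected semisimple group over $\Qb\subset\C$, with
maximal torus $T$ and Weyl group $W$. Reductive groups are treated in
Remark~\ref{main:reductive}. Fix a genus $g\geq0$, a number of punctures
$s\geq1$, and $t=(t_1,\ldots,t_s)\in T(\C)^s$. Call $t$ \emph{generic} if
\begin{equation}\label{intro:generic}
 w_1(t_1)\cdots w_s(t_s)\notin[L,L]
\end{equation}
for all $w_j\in W$ and every proper Levi subgroup $L\supset T$. Let $C_j$
be the conjugacy class of $t_j$, and put
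\[
 R=\Bigl\{(a_l,b_l,c_j)\in G^{2g}\times\prod_jC_j:
 \prod_{l=1}^g[a_l,b_l]\prod_{j=1}^sc_j=1\Bigr\},
 \qquad X=R/\!/G.
\]
We always assume that $t$ is generic and that $R$ is nonempty. The
character variety $X$ is then a symplectic orbifold of dimension
\[
 2d=(2g-2)\dim G+\sum_j\dim C_j.
\]
Write $\omega$ for the symplectic form attached to the Killing form. For
$G=\SL_n$ the variety $X$ is smooth. The twisted character variety of a
closed surface is the case $G=\SL_n$, $s=1$, $t_1=\zeta I_n$, with $\zeta$
a primitive $n$-th root of unity.

Two finite-dimensional subspaces of $\C^\times\otimes\Q$ enter the answer.
The first, $\Gamma_t$, is spanned by the numbers $\alpha(t_j)$, where
$\alpha$ runs over the roots. The second, $\Gamma_X$, is the image of
\begin{equation}\label{intro:kappa}
 \kappa:H_2(X,\Q)\longrightarrow\C^\times\otimes\Q,\qquad
 \kappa(\gamma)=\exp\Bigl(\frac1{2\pi i}\int_\gamma\omega\Bigr).
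\end{equation}

We use cohomological motives with rational coefficients, so that
$h(\Gm)=\Q\oplus\Q(-1)[-1]$. The Kummer motive $K(a)$ is the extension of
$\Q$ by $\Q(1)$ with class $a\in\Qb^\times\otimes\Q$. Put
$H^{k,p}=\Gr^W_{2p}H^k(X,\Q)$.

\begin{theoremA}
One has $\Gamma_X\subseteq\Gamma_t$, with equality if $g\geq2$. Suppose
that $t\in T(\Qb)^s$. Then the motive of $X$ over $\Qb$ is mixed Tate,
$h(X)\simeq\bigoplus_kh^k(X)[-k]$, and there is an equality of Tannakian
categories
\[
 \bigl\langle\Q(1),\ h^k(X):k\geq0\bigr\rangle^\otimes
 =\bigl\langle\Q(1),\ K(a):a\in\Gamma_X\bigr\rangle^\otimes.
\]
In particular, if every $t_j$ has finite order, then
\begin{equation}\label{intro:split}
 h(X)\simeq\bigoplus_{k,p}H^{k,p}\otimes\Q(-p)[-k].
\end{equation}
For $g\geq2$, the isomorphism~\eqref{intro:split} exists only in this case.
\end{theoremA}

Theorem~\ref{main:formula} makes the description explicit. The class
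$\kappa$ lies in $H^{2,1}\otimes\Gamma_X$. If $\Lambda$ is the dual
Lefschetz operator of $\omega$, then $h^k(X)$ is the motive attached to
the graded vector space $H^{k,*}$ and the operator
\[
 [\kappa\cup-,\Lambda]:H^{k,p}\longrightarrow H^{k,p-1}\otimes\Gamma_X.
\]
This computes the motivic cohomology of $X$, and its rational $K$-theory
when $X$ is smooth (Corollaries~\ref{app:cycles} and~\ref{app:k}). Every
period of $X$ is a polynomial over $\Qb$ in $(2\pi i)^{\pm1}$ and the
numbers $\log\alpha(t_j)$ (Corollary~\ref{app:periods}).

The Hodge-theoretic version holds for arbitrary complex eigenvalues
(Theorem~\ref{main:hodge}). For $g\geq2$, the mixed Hodge structure splits
over $\R$ exactly when $|\alpha(t_j)|=1$ for all $\alpha$ and $j$. It
splits over $\Q$ exactly when all $t_j$ have finite order. For $g\leq1$ our
criteria are stated in terms of $\Gamma_X$, which can be smaller than
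$\Gamma_t$, as rigid local systems show. We do not treat nongeneric
monodromy or integral coefficients.

\subsection{Proof strategy}

Adding an invariant flag at each puncture gives a symplectic
Deligne--Mumford stack $\wt\cX$. A self-intersection formula exhibits
$h(X)$ as a twisted direct summand of $h(\wt\cX)$
(Proposition~\ref{geom:retract}).

The symplectic form is a value of a group cocycle. Steinberg's description
of central extensions shows that its restriction to every subvariety is
logarithmic (Proposition~\ref{per:log}). A calculation on spheres in the
flag variety gives its periods (Proposition~\ref{per:formula}).

Cutting the surface into a polygon and recording relative positions of
flags stratifies $\wt\cX$. Each stratum has the motive of a torus. The form
is logarithmic, so it comes from that torus. A dimension count then forces
it to be nondegenerate there. This proves curious Lefschetz without
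computing the form on any stratum (Theorem~\ref{cell:lefschetz}).

A unipotent element of the motivic Galois group acts on $H^*(X,\C)$ by a
ring automorphism that is trivial on $\Gr^W$. If it fixes $[\omega]$, it
commutes with the Lefschetz operator, and this forces it to be the identity.
Hence the whole motive lies in the tensor category generated by $\Q(1)$ and
one submotive of $h^2(X)$. The extension class of that submotive is $\kappa$.

\subsection{Related work}

Our stratification follows the method of Mellit~\cite{Mellit} and uses
Deodhar's decomposition~\cite{Deodhar}. Mellit establishes nondegeneracy on
the strata through Seifert surfaces, and removes his regularity hypothesis
by Springer theory. For twisted $\GL_n$-character varieties, rational Hodge
splitting also follows from Markman's generators~\cite{Markman} and Shende's
computation of their weights~\cite{Shende}. For other groups, Kamgarpour,
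Nam, Whitbread, and Giannini count points under a regularity
hypothesis~\cite{KNWG}, and de Amorin studies classes in the Grothendieck
ring~\cite{deAmorin}. The Hodge--Tate and Lefschetz properties predicted
in~\cite[Conjecture~4]{KNWG} are an intermediate step below.

Lam and Speyer proved that curious Lefschetz for a rational class of type
$(2,2)$ splits a mixed Tate Hodge structure~\cite[Theorem~3.3]{LS}.
Hlavinka~\cite{Hlavinka} and Liu and Liu~\cite{LiuLiu} combined this with
injectivity of regulators to split the motives of sink-recurrent cluster
varieties. Our symplectic class is usually not rational.
Section~\ref{sec:main} gives a Tannakian form of their argument that also
determines nonsplit extensions. The relation of the symplectic form to $K_2$
goes back to Fock and Goncharov~\cite{FG}. The period formula is a complex
version of the prequantization condition for quasi-Hamiltonian
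spaces~\cite{Meinrenken}.

\section{Character varieties and their flagged models}\label{sec:geom}

Fix a Borel subgroup $B=TU$, and put $r=\dim T$ and $\nu=\dim U$. Varieties
and stacks are taken over $\Qb$ when $t$ is algebraic, and over $\C$
otherwise.

Rational motives of smooth separated Deligne--Mumford stacks satisfy
homotopy invariance. They have Gysin triangles and proper pushforwards, with
the projection and self-intersection formulas. Such a stack has the same
motive as its coarse space. See~\cite{Choudhury,Khan}. The same statements
hold for rational cohomology with its mixed Hodge structure.

\subsection{Generic monodromy}

Put $\wt C_j=G\times^B(t_jU)$. A point $[x_j,p_j]$ determines the element
$c_j=x_jp_jx_j^{-1}$ and the $c_j$-invariant flag $x_jB$. Set
\[
 M=G^{2g}\times\prod_jC_j,\qquad
 \wt M=G^{2g}\times\prod_j\wt C_j,\qquad
 \Phi=\prod_l[a_l,b_l]\prod_jc_j.
\]
Thus $R=\Phi^{-1}(1)\subset M$. Write $\wt R=\Phi^{-1}(1)\subset\wt M$, and
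put $\cX=[R/G]$ and $\wt\cX=[\wt R/G]$.

\begin{lemma}\label{geom:stable}
The group $G$ acts properly, with finite stabilizers, on $R$ and on $\wt R$.
\end{lemma}

\begin{proof}
Suppose that the tuple $(a_l,b_l,c_j)$ attached to a point lies in a proper
parabolic subgroup $P$. After conjugation, $P$ has a Levi subgroup
$L\supset T$. The semisimple part of $c_j$ is $P$-conjugate to an element of
$T$, necessarily of the form $w_j(t_j)$. Projecting the relation $\Phi=1$ to
the torus $L/[L,L]$ contradicts~\eqref{intro:generic}.

The tuples contained in no proper parabolic subgroup are the stable points
of $G^{2g+s}$ under conjugation~\cite{Richardson}. The action on the stable
locus is proper with finite stabilizers, and both varieties map
equivariantly to that locus.
\end{proof}

\subsection{The symplectic form}

Let $\langle\,,\rangle$ be the Killing form and $\theta$ the left-invariant
Maurer--Cartan form. For $G$-valued functions $f_1,\ldots,f_n$, define
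two-forms
\[
 (f_1|f_2)=\tfrac12\langle f_1^{-1}df_1\wedge df_2\,f_2^{-1}\rangle,\qquad
 (f_1|\cdots|f_n)=\sum_{l=1}^{n-1}(f_1\cdots f_l|f_{l+1}).
\]
Put $\chi=\frac1{12}\langle\theta\wedge[\theta,\theta]\rangle$. Direct
calculation gives $(f|f^{-1})=0$ and
\begin{align}
 (f_1|f_2)+(f_1f_2|f_3)&=(f_1|f_2f_3)+(f_2|f_3),\label{geom:cocycle}\\
 d(f_1|f_2)&=f_1^*\chi+f_2^*\chi-(f_1f_2)^*\chi.\label{geom:pw}
\end{align}
The form $(f_1|f_2)$ vanishes if either entry is constant. It also vanishes
if each entry is a constant element of $T$ times a $U$-valued function,
because the Lie algebra $\mathfrak u$ of $U$ is isotropic.

Consider the form obtained by inserting bars into the word $\Phi$:
\begin{equation}\label{geom:form}
 \Omega=(a_1|b_1|a_1^{-1}|b_1^{-1}|\cdots|a_g|b_g|a_g^{-1}|b_g^{-1}|
 x_1|p_1|x_1^{-1}|\cdots|x_s|p_s|x_s^{-1}).
\end{equation}
It descends to $\wt M$. With $p_j=t_j$, the same expression descends to $M$.

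\begin{proposition}[\cite{AMM,Boalch}]\label{geom:symplectic}
The map $\Phi$ is a submersion along $R$ and along $\wt R$. The restrictions
of $\Omega$ descend to symplectic forms $\omega$ on $\cX$ and $\wt\omega$ on
$\wt\cX$.
\end{proposition}

\begin{proof}
The form $(a|b|a^{-1}|b^{-1})$ makes $G^2$ a quasi-Hamiltonian $G$-space, and
$(x|t_j|x^{-1})$ does the same for $C_j$~\cite{AMM}. Boalch proves this for
$\wt C_j$ with the form $(x|p|x^{-1})$, in the complex algebraic
setting~\cite{Boalch}. By~\eqref{geom:cocycle}, the fusion product of these
spaces has form $\Omega$ and moment map $\Phi$. A quasi-Hamiltonian moment
map is submersive at points with finite stabilizer. Its fiber over $1$ then
has a symplectic quotient, by the reduction theorem of~\cite{AMM}.
Lemma~\ref{geom:stable} supplies the hypothesis.
\end{proof}

We use the same letters for the pullbacks of these forms to $R$ and $\wt R$.
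Since $G$ is connected and $H^1(G,\Q)=H^2(G,\Q)=0$, pullback gives an
isomorphism of mixed Hodge structures
\begin{equation}\label{geom:h2}
 H^2(X,\Q)\simeq H^2(R,\Q).
\end{equation}

\subsection{Forgetting the flags}

Let $H_j$ be the identity component of the centralizer of $t_j$. Its Borel
subgroup $B_j=B\cap H_j$ is the centralizer of $t_j$ in $B$. The
$B$-conjugacy class of $t_j$ is a $U$-orbit in $t_jU$, and hence is closed.
Thus $Z_j=G/B_j$ embeds in $\wt C_j$ as a closed subvariety, by
$xB_j\mapsto[x,t_j]$. Let $Z\subset\wt R$ be the inverse image of
$\prod_jZ_j$, and put $\cZ=[Z/G]$. We obtain maps
\[
 \cX\xleftarrow{\ q\ }\cZ\xrightarrow{\ \iota\ }\wt\cX.
\]
Write $e=\sum_j\dim H_j/B_j$, so that $\dim\wt\cX=2d+2e$.

\begin{proposition}\label{geom:retract}
One has $\iota^*\wt\omega=q^*\omega$. The composite
\[
 h(\cX)\xrightarrow{\ \iota_*q^*\ }h(\wt\cX)(e)[2e]
 \xrightarrow{\ q_*\iota^*\ }h(\cX)
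\]
is multiplication by a nonzero integer.
\end{proposition}

\begin{proof}
On $Z$ we may take $p_j=t_j$ in~\eqref{geom:form}, which proves the first
assertion.

The map $Z\to R$ is a base change of $\prod_jZ_j\to\prod_jC_j$. It is
therefore smooth and proper, and each fiber is a disjoint union of a fixed
number of copies of $\prod_jH_j/B_j$. In particular, $Z$ is smooth of
codimension $e$ in $\wt R$. This is also the codimension of $\prod_jZ_j$ in
$\prod_j\wt C_j$, so the normal bundle $\mathcal N$ of $\iota$ is pulled
back from that inclusion.

The normal space of $Z_j$ at $[1,t_j]$ is
$\mathfrak u/(\Ad t_j-1)\mathfrak u$. Its $T$-weights are the positive roots
of $H_j$, which are opposite to the tangent weights of $H_j/B_j$. Hence
$c_e(\mathcal N)$ has degree $(-1)^e\prod_j|W(H_j)|$ on every component of
every fiber. The self-intersection and projection formulas identify the
composite with multiplication by $q_*c_e(\mathcal N)\ne0$.
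\end{proof}

\section{Logarithmic poles and periods}\label{sec:periods}

In this section we work over $\C$. A regular form on a smooth variety is
\emph{logarithmic} if it has logarithmic poles on every smooth
compactification with normal crossing boundary.

\subsection{Logarithmic poles}

\begin{proposition}\label{per:log}
For every smooth variety $S$ mapping to $\wt R$, the pullback of $\wt\omega$
to $S$ is logarithmic. The same holds for $R$ and $\omega$. In particular,
$[\omega]\in F^2H^2(X,\C)$.
\end{proposition}

\begin{proof}
We may assume that $S$ is irreducible. Let $L$ be an algebraic closure of
$\C(S)$. The generic point gives elements $a_l,b_l,x_j\in G(L)$ and
$p_j\in t_jU(L)$ with $\Phi=1$. Let $V$ be the quotient of $\Omega^2_{L/\C}$
by the $\Q$-span of the forms $d\log f\wedge d\log f'$.

By~\eqref{geom:cocycle}, the bracket defines a central extension
$\widehat G$ of $G(L)$ by $V$. It has a set-theoretic section
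$f\mapsto\hat f$ with
\[
 \hat f_1\hat f_2=(f_1|f_2)\cdot\widehat{f_1f_2},\qquad
 \widehat{f^{-1}}=\hat f^{-1}.
\]
The map $H_2(T(L),\Q)\to H_2(G(L),\Q)$ is surjective. Indeed, the Schur
multiplier of a simply connected group over an algebraically closed field is
generated by commutators of lifts of elements of the maximal
torus~\cite[\S7]{Steinberg}, and a finite central quotient does not change
rational homology. On $T(L)$ the cocycle is zero in $V$, since the Killing
form is integral on cocharacters. Hence the extension has a homomorphic
section $\sigma$.

The section $f\mapsto\hat f$ is a homomorphism on $G(\C)$ and on
$T(\C)U(L)$. On each of these groups it differs from $\sigma$ by a
homomorphism to $V$. The group $G(\C)$ is perfect, and $U(L)$ lies in the
commutator subgroup of $T(\C)U(L)$. Both differences therefore vanish, and
$\hat p_j=\sigma(p_j)$. Commutators and conjugation do not depend on the
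choice of lifts. The image of the form~\eqref{geom:form} in $V$ is
consequently
\[
 \prod_l[\hat a_l,\hat b_l]\prod_j\hat x_j\hat p_j\hat x_j^{-1}
 =\sigma(\Phi)=1.
\]

Thus the form is a linear combination of forms $d\log f\wedge d\log f'$ over
a finite extension of $\C(S)$. Such forms have logarithmic poles at every
divisorial valuation. In characteristic zero, the module of logarithmic
differentials commutes with finite extension of such a valuation. Our form
therefore has logarithmic poles at the generic point of each boundary divisor
of a compactification of $S$. This suffices because the sheaf of logarithmic
forms is locally free. The last assertion follows by taking $S=R$ and
using~\eqref{geom:h2}.
\end{proof}

\subsection{The periods of the symplectic form}

Identify $\mathfrak t=X_*(T)\otimes\C$, and choose $\xi_j\in\mathfrak t$
with $\exp\xi_j=t_j$. Let $\lambda_j\in H^2(\wt M,\Q)\otimes X_*(T)$ be the
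Chern class of the $T$-bundle $G/U\to G/B$, pulled back along the $j$-th
flag.

\begin{proposition}\label{per:formula}
In $H^2(\wt R,\C)$ one has
\begin{equation}\label{per:congruence}
 [\wt\omega]\equiv\pm2\pi i\sum_j\langle\lambda_j,\xi_j\rangle
 \pmod{(2\pi i)^2H^2(\wt R,\Q)},
\end{equation}
where the sign depends only on conventions.
\end{proposition}

\begin{proof}
Equation~\eqref{geom:pw} gives $d\Omega=-\Phi^*\chi$ on $\wt M$. The periods
of $\chi$ lie in $(2\pi i)^2\Q$, and $H_2(G,\Q)=0$. For a rational two-cycle
$\gamma$ in $\wt M$, choose a three-chain $\Delta$ in $G$ with boundary
$\Phi_*\gamma$, and put
\[
 I(\gamma)=\int_\gamma\Omega+\int_\Delta\chi\ \in\ \C/(2\pi i)^2\Q.
\]
By Stokes' theorem this depends only on the homology class of $\gamma$. For
a cycle in $\wt R$ it equals $\int_\gamma\wt\omega$.

We have $H_2(\wt M,\Q)=\bigoplus_jH_2(G/B,\Q)$. It thus suffices to evaluate
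$I$ on a sphere $S^2\to G/T$, mapped into one factor $\wt C_j$ by
$xT\mapsto[x,t_j]$, with all other coordinates constant. On this sphere
$\Omega=(x|t_j|x^{-1})$, and $\Phi$ is a two-sided translate of
$xt_jx^{-1}$.

For $u\in[0,1]$, put $\tau=\exp(u\xi_j)$ and $f=x\tau x^{-1}$. On
$[0,1]\times G$ we compute
\[
 (x|\tau|x^{-1})=\beta+\langle\theta,\xi_j\rangle\wedge du,\qquad
 \beta=-\tfrac12\langle\Ad_\tau^{-1}\theta\wedge\theta\rangle.
\]
The form $\beta$ descends to $[0,1]\times G/T$. It vanishes at $u=0$ and
equals $(x|t_j|x^{-1})$ at $u=1$. Applying~\eqref{geom:pw} gives
\[
 d\beta+f^*\chi=-d\langle\theta,\xi_j\rangle\wedge du.
\]
The map $f$ is constant at $u=0$, so the integral of the left side over
$[0,1]\times S^2$ is $I(S^2)$. The $\mathfrak t$-component of $\theta$ is a
connection on $G\to G/T$. The right side therefore integrates to
$\pm2\pi i\langle\lambda_j(S^2),\xi_j\rangle$.
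\end{proof}

\begin{corollary}\label{per:gamma}
There are classes $\omega_0\in H^2(X,\Q)$ and $\omega_1\in W_2H^2(X,\C)$
with
\[
 (2\pi i)^{-2}[\omega]=\omega_0+\omega_1.
\]
Moreover $\Gamma_X\subseteq\Gamma_t$, with equality if $g\geq2$.
\end{corollary}

\begin{proof}
Restrict~\eqref{per:congruence} to $Z$. By the proof of
Proposition~\ref{geom:retract}, a rational multiple of
$q_*(c_e(\mathcal N)\cup-)$ is a left inverse of
$q^*:H^2(R,\Q)\to H^2(Z,\Q)$. It is a morphism of mixed Hodge structures,
and Chern classes have weight two. Together with~\eqref{geom:h2}, this gives
the decomposition.

The same left inverse shows that $H_2(Z,\Q)\to H_2(X,\Q)$ is surjective.
Hence
\[
 \Gamma_X=\Bigl\{\exp\sum_j\langle\lambda_j(\gamma),\xi_j\rangle:
 \gamma\in H_2(Z,\Q)\Bigr\}\subseteq\Gamma_t.
\]
Equality will follow if the vectors $(\lambda_j(\gamma))_j$ span
$X_*(T)_\Q^s$.

Suppose that $g\geq2$. Choose a coroot $\lambda$, a map $S^2\to G/T$ of
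degree $\lambda$, and elements $w_j\in W$. Let $w$ be a Coxeter element.
Since $w-1$ is invertible on $\mathfrak t$, there is $\xi\in\mathfrak t$ with
\[
 \exp((w-1)\xi)\prod_jw_j(t_j)=1.
\]
Cover $S^2$ by the interiors of two closed discs $D_1,D_2$, with a
subordinate partition of unity $\rho_1,\rho_2$. Choose maps $y_l:S^2\to G$
that lift the given map over $D_l$. Writing $y$ for any local lift, put
\[
 a_l=y_l\dot wy_l^{-1},\qquad
 b_l=y_l\exp(\rho_l\xi)y_l^{-1}\quad(l=1,2),\qquad
 [x_j,p_j]=[y\dot w_j,t_j],
\]
and take $a_l=b_l=1$ for $l>2$. Then
$[a_l,b_l]=y\exp(\rho_l(w-1)\xi)y^{-1}$ everywhere for $l=1,2$, so
$\Phi=1$. We have constructed a sphere in $Z$ with degrees
$(w_j^{-1}\lambda)_j$. These vectors span $X_*(T)_\Q^s$: one may vary a
single $w_j$, and $X_*(T)_\Q$ has no nonzero $W$-coinvariants.
\end{proof}

\section{Torus strata and curious Lefschetz}\label{sec:cells}

\begin{definition}\label{cell:definition}
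Let $V=\bigoplus_pV^p$ be a finite-dimensional graded vector space. An
operator $L$ of degree two is \emph{Lefschetz with center $c$} if
$L^n:V^{c-n}\to V^{c+n}$ is bijective for every $n\geq0$.
\end{definition}

We apply this to $V^p=\Gr^W_{2p}H^*(-,\C)$. A class in $H^2$ acts on this
space through its image in $\Gr^W_4H^2$.

\subsection{The polygon model}

The stack $\wt\cX$ classifies $G$-local systems on a surface of genus $g$
with $s$ punctures, with a flat $B$-reduction near each puncture. The
monodromy of the $j$-th reduction is required to project to $t_j\in B/U$.

Put $m=2g+s-1$. We have $m\geq1$, since otherwise $R\ne\varnothing$ would
force $t_1=1$, contrary to~\eqref{intro:generic}. Choose a graph on the
closed surface whose vertices are the punctures and whose complement is a
disc. It has $m$ edges, and cutting along it gives a polygon with $2m$ sides.

Trivialize a local system on the polygon, in such a way that the flag at a
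chosen corner is the standard one. The remaining data are flags
\[
 F_0=B,\quad F_1,\ \ldots,\ F_{2m-1},\quad F_{2m}=F_0
\]
at the corners, and an element $\gamma_\epsilon\in G$ for each edge
$\epsilon$. This element carries the pair of flags at the ends of one side
over $\epsilon$ to the corresponding pair on the other side. Let $Y$ be the
variety of these data, and let $\mu:Y\to T^s$ record the monodromies of the
reductions. Then $\mu^{-1}(t)$ is the subvariety of $\wt R$ on which one flag
is standard, and
\begin{equation}\label{cell:model}
 \wt\cX=[\mu^{-1}(t)/B],\qquad \dim\wt\cX=(m-1)\dim G-sr.
\end{equation}

By a \emph{stratification} we mean a finite ordered partition into locally
closed subsets in which every initial union is open.

\begin{lemma}\label{cell:cells}
The variety $Y$ has a $B$-stable stratification whose strata are isomorphic
to $\Gm^a\times\A^b$, with $a+2b=m\dim G$.
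\end{lemma}

\begin{proof}
We repeatedly use that a torsor under a connected solvable group over
$\Gm^a\times\A^b$ is trivial. This holds because the base is affine and has
trivial Picard group.

First fix the relative position $w_\epsilon\in W$ of the pair of flags along
each edge, and choose reduced expressions. The chain $F_0,\ldots,F_{2m}$
refines uniquely to a closed gallery
\[
 E_0=B,\ E_1,\ \ldots,\ E_\ell=B,\qquad
 \ell=2\sum_\epsilon\ell(w_\epsilon),
\]
in which $E_{n-1}$ and $E_n$ are in a prescribed simple relative position
$\sigma_n$. Next fix the elements $v_n\in W$ with $E_n\in Bv_nB/B$. Relative
positions are semicontinuous for the Bruhat order. The resulting $B$-stable
subsets can therefore be ordered lexicographically to form a stratification.

Given $E_{n-1}$, the flag $E_n$ runs over an affine line. If
$v_{n-1}\sigma_n>v_{n-1}$, every point of the line has
$v_n=v_{n-1}\sigma_n$. Otherwise exactly one point has
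$v_n=v_{n-1}\sigma_n$, and the others have $v_n=v_{n-1}$. The variety $D$ of
galleries with the given positions is thus an iterated bundle with fibers
$\A^1$, a point, or $\Gm$. Hence $D\simeq\Gm^z\times\A^u$, where $u$ counts
the ascending steps and $z$ the stationary ones. Since $v_0=v_\ell=1$, there
are also $u$ descending steps, and $z+2u=\ell$.

The stabilizer of a pair of flags in position $w$ is conjugate to
\[
 B_w=B\cap\dot wB\dot w^{-1}\simeq\Gm^r\times\A^{\nu-\ell(w)}.
\]
The two maps $D\to G/B_{w_\epsilon}$ given by the sides over $\epsilon$ lift
to $G$. These lifts identify the choices of $\gamma_\epsilon$ with
$B_{w_\epsilon}$. The stratum is therefore
$D\times\prod_\epsilon B_{w_\epsilon}$, and
\[
 a=z+mr,\qquad b=u+m\nu-\ell/2,\qquad a+2b=m(r+2\nu).\qedhere
\]
\end{proof}

\subsection{Nondegeneracy on the strata}

\begin{proposition}\label{cell:strata}
The stack $\wt\cX$ has a stratification by smooth connected substacks $\cS$,
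each with a morphism to a torus $A$, such that:
\begin{enumerate}
\item pullback $h(A)\to h(\cS)$ is an isomorphism;
\item $\wt\omega|_{\cS}$ is the pullback of a nondegenerate
translation-invariant form on $A$;
\item $\tfrac12\dim A+\operatorname{codim}\cS=d+e$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider a stratum $\Gm^a\times\A^b$ of Lemma~\ref{cell:cells}. Its units are
constant multiples of characters of $\Gm^a$. Thus $\mu$ restricts to a
translate of a homomorphism $\Gm^a\to T^s$. Each connected component $S$ of
the fiber over $t$ is $B$-stable and has the form
\[
 S\simeq Q\times\A^b,\qquad Q\text{ a torus},\qquad\dim Q\geq a-sr.
\]
We take the stacks $\cS=[S/B]$ as strata.

The connected group $B$ scales each unit on $S$ by a character. The
projection $S\to Q$ is therefore equivariant for a homomorphism
$B\to T\to Q$. The kernel of $T\to Q$ is finite. Otherwise a nontrivial
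subtorus would act on a fiber $\A^b$. It would have a fixed point, since
$\A^b$ has Euler characteristic one, contrary to Lemma~\ref{geom:stable}.

Let $A$ be the cokernel of $T\to Q$. The maps $[S/T]\to[S/B]$ and
$[S/T]\to[Q/T]$ are bundles of affine spaces, and $A$ is the coarse space of
$[Q/T]$. This proves~(1).

By Proposition~\ref{per:log}, the form $\wt\omega|_S$ is logarithmic.
Compactifying by a product of projective lines shows that a logarithmic form
on $Q\times\A^b$ is the pullback of an invariant form on $Q$. Our form
annihilates the tangent spaces of the $T$-orbits, so it comes from an
invariant form $\omega_A$ on $A$.

Put $\delta=\operatorname{codim}\cS$. We have $\dim A=\dim Q-r$ and
$\dim\cS=\dim A+b-\nu$. Lemma~\ref{cell:cells} and~\eqref{cell:model} give
\[
 \dim\wt\cX=(a-sr-r)+2(b-\nu)\leq\dim A+2(b-\nu).
\]
Restriction of a symplectic form to a subspace of codimension $\delta$ lowers
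its rank by at most $2\delta$. Consequently
\[
 \dim A\ \geq\ \operatorname{rank}\omega_A\ \geq\ \dim\wt\cX-2\delta
 \ =\ 2\dim\cS-\dim\wt\cX\ \geq\ \dim A.
\]
Equality holds throughout, which proves~(2) and~(3).
\end{proof}

\begin{theorem}\label{cell:lefschetz}
The motive $h(X)$ belongs to the thick subcategory generated by the Tate
motives, and $H^*(X,\Q)$ is mixed Tate. Cup product with $[\omega]$ on
$\Gr^WH^*(X,\C)$ is Lefschetz with center $d$.
\end{theorem}

\begin{proof}
Add the strata of Proposition~\ref{cell:strata} one at a time. If $\cS$ is
closed of codimension $\delta$ in an open union $\mathcal V$ of strata, the
Gysin triangle reads
\[
 h(A)(-\delta)[-2\delta]\longrightarrow h(\mathcal V)
 \longrightarrow h(\mathcal V\setminus\cS)\longrightarrow.
\]
By induction, the motive and the cohomology of $\wt\cX$ are mixed Tate.

The cohomology of $A$ is an exterior algebra on classes of weight two. The
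nondegenerate form $\omega_A$ acts on it as a Lefschetz operator with center
$\frac12\dim A$. After the twist by $-\delta$, the center becomes $d+e$ for
every stratum. The long exact cohomology sequence commutes with cup product
by $[\wt\omega]$ and remains exact on $\Gr^W$. The five lemma now shows that
$[\wt\omega]$ is Lefschetz with center $d+e$ on $\wt\cX$.

The two maps of Proposition~\ref{geom:retract} intertwine cup product by
$[\omega]$ and by $[\wt\omega]$. All assertions pass to this direct summand,
and the twist moves the center to $d$.
\end{proof}

\section{The motivic Galois group}\label{sec:main}

We recall the structure of mixed Tate motives over number fields, and hence
over $\Qb$, from~\cite{Levine,DG}. Their triangulated category has a bounded
$t$-structure. Its heart $\MT(\Qb)$ is Tannakian, with a weight filtration
and exact Betti, de Rham, and Hodge realizations. Morphisms of degree at
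least two between objects of the heart vanish, and
\[
 \Ext^1(\Q,\Q(n))=K_{2n-1}(\Qb)_\Q\qquad(n\geq1).
\]
For $n=1$, Hodge realization is the inclusion
$\Qb^\times\otimes\Q\subset\C^\times\otimes\Q$.

The functor $\Gr^W$ identifies $\MT(\Qb)$ with the graded representations of
a free graded pro-nilpotent Lie algebra. Its generators of degree $-n$ are
dual to $K_{2n-1}(\Qb)_\Q$. A finite-dimensional subspace
$\Gamma\subset\Qb^\times\otimes\Q$ determines an abelian quotient
$\Gamma^\vee$, placed in degree $-1$. The representations of this quotient
form the category generated by $\Q(1)$ and the motives $K(a)$, $a\in\Gamma$.
They are the graded spaces $V$ with an operator
\[
 N:V^p\longrightarrow V^{p-1}\otimes\Gamma
\]
whose components commute. Write $\Kum(V,N)$ for the corresponding motive. Its
piece of weight $2p$ is $V^p\otimes\Q(-p)$.

\begin{lemma}\label{main:rigidity}
Let $V$ be a finite-dimensional complex vector space with a finite increasing
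filtration $V_p$. Suppose that $LV_p\subset V_{p+2}$ and that $L$ is
Lefschetz on $\Gr V$. If $\phi$ commutes with $L$ and
$\phi V_p\subset V_{p-1}$ for all $p$, then $\phi=0$.
\end{lemma}

\begin{proof}
If $\phi\ne0$, take the largest $n\geq1$ with $\phi V_p\subset V_{p-n}$ for
all $p$. Then $\phi$ induces a nonzero endomorphism of $\Gr V$ of degree $-n$
commuting with $\Gr L$. The operator $\Gr L$ and the centered grading belong
to an $\mathfrak{sl}_2$-triple. The induced endomorphism is then a highest
weight vector of negative weight in $\operatorname{End}(\Gr V)$, which is
impossible.
\end{proof}

Let $\bar\omega\in H^{2,2}$ be the image of the rational class $\omega_0$ of
Corollary~\ref{per:gamma}. Write $L$ for cup product with $\bar\omega$ on
$H^{*,*}$. By Theorem~\ref{cell:lefschetz}, there is a unique operator
$\Lambda:H^{k,p}\to H^{k-2,p-2}$ such that $[L,\Lambda]$ acts on $H^{k,p}$ by
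$p-d$.

Since $\cX$ is smooth, $H^k$ has weights at least $k$. In particular
$W_2H^2=H^{2,1}$. Corollary~\ref{per:gamma} then shows that the
map~\eqref{intro:kappa} is an element
\[
 \kappa=\exp(2\pi i\,\omega_1)\in H^{2,1}\otimes\Gamma_X.
\]
Write $L_\kappa:H^{k,p}\to H^{k+2,p+1}\otimes\Gamma_X$ for cup product with
this element.

\begin{theorem}\label{main:formula}
Suppose that $t\in T(\Qb)^s$. The motives $h^k(X)$ and $\Q(1)$ generate the
same Tannakian category as the motives $K(a)$, $a\in\Gamma_X$, and $\Q(1)$.
There are isomorphisms
\[
 h^k(X)\simeq\Kum(H^{k,*},N),\qquad N=[L_\kappa,\Lambda],
\]
compatible with cup products.
\end{theorem}

\begin{proof}
If $d=0$, then $X$ is finite and there is nothing to prove. Otherwise
$\bar\omega\ne0$ by Theorem~\ref{cell:lefschetz}. Let $E\subset h^2(X)$ be
the inverse image of the line in $\Gr^W_4h^2(X)$ spanned by $\bar\omega$. It
is an extension
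\begin{equation}\label{main:extension}
 0\longrightarrow H^{2,1}\otimes\Q(-1)\longrightarrow E
 \longrightarrow\Q(-2)\longrightarrow0,
\end{equation}
and its complex Betti realization contains $[\omega]$.

The class $\omega_0$ is a rational lift of $\bar\omega$. By
Proposition~\ref{per:log}, the class $\omega_0+\omega_1$ is a lift in $F^2$.
The Hodge extension class is represented by their difference. We fix the sign
in the identification of $\Ext^1$ so that it equals $\kappa$. Hodge
realization is injective on $\Ext^1(\Q,\Q(1))$, so $\kappa$ is also the
motivic class of~\eqref{main:extension}.

Write $\kappa=\sum_nx_n\otimes a_n$, where the $a_n$ form a basis of
$\Gamma_X$. The $x_n$ are linearly independent, because $\Gamma_X$ is the
image of $\kappa$. Each $K(a_n)$ is then a quotient of $E(2)$. Conversely,
$E(2)$ embeds in a sum of the $K(a_n)$ and Tate motives. Thus
$E\oplus\Q(1)$ generates the Kummer category of $\Gamma_X$.

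Let $\mathcal G$ be the Tannakian group of $\Q(1)\oplus\bigoplus_kh^k(X)$
for the Betti fiber functor. Suppose that $u\in\mathcal G(\C)$ acts trivially
on $E\oplus\Q(1)$. Cup product is a morphism of motives, so $u$ acts on
$H^*(X,\C)$ by a ring automorphism. It fixes $[\omega]$, and hence commutes
with cup product by this class. It also preserves the weight filtration and
acts trivially on the graded pieces, which are sums of Tate motives.
Theorem~\ref{cell:lefschetz} and Lemma~\ref{main:rigidity}, applied to
$\phi=u-1$, give $u=1$. Therefore $E\oplus\Q(1)$ is a faithful representation
of $\mathcal G$, and so is a tensor generator. This proves the first
assertion.

It follows that $h^k(X)=\Kum(H^{k,*},N)$ for some operator $N$. Compatibility
with cup product says that $N$ is a derivation, and~\eqref{main:extension}
gives $N\bar\omega=\kappa$. Thus $[N,L]=L_\kappa$. On the other hand,
$L_\kappa$ commutes with $L$ and raises $p$ by one. The Jacobi identity gives
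\[
 [[L_\kappa,\Lambda],L]=[[L,\Lambda],L_\kappa]=L_\kappa.
\]
The components of $N-[L_\kappa,\Lambda]$ therefore commute with $L$ and lower
$p$. They vanish by Lemma~\ref{main:rigidity}.
\end{proof}

\begin{proof}[Proof of Theorem A]
The comparison of $\Gamma_X$ with $\Gamma_t$ is Corollary~\ref{per:gamma}.
The motive is mixed Tate by Theorem~\ref{cell:lefschetz}. It is the sum of
its shifted cohomology objects because morphisms of degree at least two
vanish. The equality of categories is Theorem~\ref{main:formula}. It shows
that~\eqref{intro:split} holds if and only if $\Gamma_X=0$. Finally,
$\Gamma_t=0$ if and only if every $t_j$ has finite order.
\end{proof}

\begin{theorem}\label{main:hodge}
Let $t\in T(\C)^s$ be any generic tuple. The mixed Hodge structure on
$H^*(X)$ splits over $\Q$ if and only if $\Gamma_X=0$. It splits over $\R$ if
and only if every element of $\Gamma_X$ has absolute value one. For $g\geq2$
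these conditions say, respectively, that all $\alpha(t_j)$ are roots of
unity, and that all $\alpha(t_j)$ have absolute value one.
\end{theorem}

\begin{proof}
Repeat the proof of the first assertion of Theorem~\ref{main:formula} in the
Tannakian category of mixed Tate Hodge structures over $\Q$ or over $\R$. It
shows that $H^*(X)$ lies in the category generated by the Tate object and the
substructure~\eqref{main:extension}. Hence $H^*(X)$ splits exactly when that
extension splits. Its class is $\kappa$ over $\Q$ and $\log|\kappa|$ over
$\R$. Corollary~\ref{per:gamma} gives the last assertion.
\end{proof}

\begin{remark}\label{main:reductive}
Let $G$ be connected reductive, with derived group $G'$ and connected center
$Z_G$. Genericity now includes the condition $\prod_jt_j\in G'$. We may write
$t_j=z_jt_j'$ with $z_j\in Z_G$, $t'_j\in G'$, and $\prod_jz_j=1$. The tuple
$t'$ is generic and has the same root values as $t$. If $X'$ is its character
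variety, then
\[
 X=(X'\times Z_G^{2g})/\Pi,\qquad\Pi=(Z_G\cap G')^{2g}.
\]
The group $\Pi$ acts trivially on the cohomology of the torus, so
$h(X)\simeq h(X')^\Pi\otimes h(Z_G^{2g})$. The form~\eqref{geom:form} is
$\Pi$-invariant. Thus $h^2(X)$ contains $E^\Pi$, whose extension class is
again $\kappa$. Theorem~A and Theorem~\ref{main:hodge} therefore hold for
$X$, with $\Gamma_{X'}$ in place of $\Gamma_X$ and with orders taken modulo
the center. The operator $N$ is that of $X'$ on the first factor and zero on
the second. This covers the $\GL_n$-character varieties
of~\cite{HRV,Mellit}.
\end{remark}

\section{Cycles, \texorpdfstring{$K$}{K}-theory, and periods}\label{sec:app}

Assume throughout this section that $t\in T(\Qb)^s$, and retain the operator
$N$ of Theorem~\ref{main:formula}.

\begin{corollary}\label{app:cycles}
The motivic cohomology of $X$ over $\Qb$ is
\begin{align*}
 \HM^k(X,\Q(p))\simeq{}&
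 \ker\bigl(N:H^{k,p}\to H^{k,p-1}\otimes\Qb^\times\bigr)\\
 &\oplus\coker\bigl(N:H^{k-1,p}\to H^{k-1,p-1}\otimes\Qb^\times\bigr)
 \oplus\bigoplus_{n\geq2}H^{k-1,p-n}\otimes K_{2n-1}(\Qb).
\end{align*}
In particular, $\CH^p(X)_\Q\simeq W_{2p}H^{2p}(X,\Q)$.
\end{corollary}

\begin{proof}
The decomposition of $h(X)$ gives
\[
 \HM^k(X,\Q(p))\simeq\Hom(\Q(-p),h^k(X))\oplus\Ext^1(\Q(-p),h^{k-1}(X)).
\]
For a graded representation $V$ of the free Lie algebra, these two functors
are the kernel and the cokernel of the action of the generators,
\[
 V^p\longrightarrow\bigoplus_{n\geq1}V^{p-n}\otimes K_{2n-1}(\Qb).
\]
By Theorem~\ref{main:formula}, the component with $n=1$ is $N$ and the others
vanish. For $k=2p$, use that $H^{k',p'}=0$ whenever $2p'<k'$.
\end{proof}

The last assertion needs only the mixed Tate property, as in Totaro's
treatment of linear varieties~\cite{Totaro}. The remaining groups depend on
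the extensions.

\begin{corollary}\label{app:k}
Suppose that every $t_j$ has finite order. For every field $F\supset\Qb$,
\[
 \HM^n(X_F,\Q(w))\simeq\bigoplus_{k,p}
 H^{k,p}\otimes\HM^{n-k}(F,\Q(w-p)),
\]
and the realizations of motivic cohomology classes span $H^*(X,\Q)$. If $X$
is smooth, as it is for $\SL_n$ and $\GL_n$, then
\[
 K_n(X_F)_\Q\simeq\bigoplus_{k,p}H^{k,p}\otimes K_{n+k-2p}(F)_\Q.
\]
\end{corollary}

\begin{proof}
Extend~\eqref{intro:split} to $F$ and apply $\Hom(\Q(-w)[-n],-)$. The
inclusions of the Tate summands are motivic classes whose realizations span
the cohomology. For smooth $X$, sum over $w$ using
$K_n(X_F)_\Q=\bigoplus_w\HM^{2w-n}(X_F,\Q(w))$.
\end{proof}

\begin{corollary}\label{app:degree}
The rational motive over $\C$ of the twisted $\SL_n$- or $\GL_n$-character
variety of a closed surface does not depend on the primitive $n$-th root of
unity $\zeta$.
\end{corollary}

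\begin{proof}
The varieties for different choices of $\zeta$ are conjugate under
$\operatorname{Gal}(\Qb/\Q)$. Conjugation preserves the isomorphism class of
a sum of shifted Tate motives, so~\eqref{intro:split} applies.
\end{proof}

\begin{corollary}\label{app:periods}
The periods of $X$ over $\Qb$, together with $(2\pi i)^{\pm1}$, generate the
algebra
\[
 \Qb\bigl[(2\pi i)^{\pm1},\ \log a:a\in\Gamma_X\bigr].
\]
\end{corollary}

\begin{proof}
The periods of subquotients, tensor products, and duals of a mixed Tate
motive lie in the $\Qb$-algebra generated by its periods and
$(2\pi i)^{\pm1}$. This algebra therefore depends only on the Tannakian
category generated by the motive and $\Q(1)$. For $K(a)$ it is
$\Qb[(2\pi i)^{\pm1},\log a]$. Now apply Theorem~A.
\end{proof}

\end{document}
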